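\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Rough singular integrals with variable coefficients]{Weak type (1,1) bounds for rough singular integrals on Riemannian and Carnot--Carath\'eodory spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{rough kernels, weak (1,1) estimates, maximal truncations, H\"ormander vector fields, variable coefficients}

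\begin{abstract}
We prove a variable coefficient version of the weak type $(1,1)$ theorems of Seeger and Tao. It applies to operators of the form $\int K(t)f(\gamma(x,t))\,dt$, where $K$ is a homogeneous kernel of class $L\log L$, and to their maximal truncations. The map $\gamma$ may be the exponential map of a Riemannian metric, or that of an arbitrary system of H\"ormander vector fields and their commutators. No group structure, equiregularity or $L^2$ bound is assumed.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $\Omega$ be homogeneous of degree zero on $\R^n\setminus\{0\}$, with mean value zero on the unit sphere. When no smoothness is imposed on $\Omega$, the operator
\begin{equation}\label{classical}
f\longmapsto \mathrm{p.v.}\int_{\R^n}\frac{\Omega(t)}{|t|^n}f(x-t)\,dt
\end{equation}
is the basic example of a rough singular integral.

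Its $L^p$ boundedness for $1<p<\infty$ and $\Omega\in L\log L$ goes back to the 1956 paper of Calder\'on and Zygmund \cite{CZ}. The first weak type $(1,1)$ results appeared in 1988, in work of Christ \cite{Ch}, Christ and Rubio de Francia \cite{CR}, and Hofmann \cite{Ho}. In 1996, Seeger \cite{Se} proved that \eqref{classical} is of weak type $(1,1)$ for all $n$ and all $\Omega\in L\log L$. In 1999, Tao \cite{Tao} extended this to convolution on homogeneous groups. The maximal truncation of \eqref{classical} was treated by Lai \cite{Lai} in 2025, and variational and sparse refinements followed \cite{BS,Wu}. Kernels $\Omega(x-y)K(x,y)$ with a H\"older continuous factor $K$ were studied by Ding and Lai \cite{DL}, and their maximal truncations by Lai and Xu \cite{LX}.

In these results the rough factor is invariant under a group of translations. On a manifold, $x-t$ has to be replaced by a smooth map $\gamma(x,t)$. For smooth kernels the resulting operators are well understood. Their $L^p$ theory is due to Christ, Nagel, Stein and Wainger \cite{CNSW}, and when the relevant vector fields span they are Calder\'on--Zygmund operators for the balls of Nagel, Stein and Wainger \cite{NSW}; see \cite[Section 8.1]{StSt}. For rough kernels, we are not aware of a weak type $(1,1)$ theorem even when $\gamma$ is a Riemannian exponential map. One cannot simply freeze the coefficients: this changes the argument of $\Omega$, and the $L\log L$ norm controls no modulus of continuity.

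In this paper, we prove such a theorem. Fix positive integers $a_1,\dots,a_N$. For $t\in\R^N$ and $r>0$, put
\[
\delta_rt=(r^{a_1}t_1,\dots,r^{a_N}t_N),\qquad Q=\sum_la_l,\qquad
\rho(t)=\Big(\sum_lt_l^{2a/a_l}\Big)^{1/(2a)},
\]
where $a=a_1\cdots a_N$. Throughout, $\Omega$ is a function on $\R^N\setminus\{0\}$ with $\Omega(\delta_rt)=\Omega(t)$, and its norms are taken over $\{1\le\rho\le2\}$. The cancellation condition is
\begin{equation}\label{cancel}
\int_{1\le\rho(t)\le2}\Omega(t)\rho(t)^{-Q}\,dt=0.
\end{equation}

Let $U\subset\R^n$ be open. Let $\gamma$ be a smooth map from a neighborhood of $U\times\{0\}$ in $U\times\R^N$ to $U$, with $\gamma(x,0)=x$. We make two assumptions.
\begin{itemize}
\item[(A1)] The vector fields $X_l(x)=\partial_{t_l}\gamma(x,0)$, $1\le l\le N$, span $\R^n$ at each $x\in U$.
\item[(A2)] There is a smooth $N\times N$ matrix $m(x,t)$ with $m(x,0)=I$ such that
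\[
\partial_{t_k}\gamma(x,t)=\sum_lm_{lk}(x,t)X_l(\gamma(x,t)),
\]
and $|m_{lk}(x,t)|\lesssim\rho(t)^{a_l-a_k}$ for $a_l>a_k$ and small $t$, locally uniformly in $x$.
\end{itemize}
Condition (A2) expresses the compatibility of $\gamma$ with the dilations. It follows from (A1) when all $a_l$ are equal. Given a smooth cutoff $\psi(x,t)$, define
\begin{align*}
T_{\Omega,\eta}f(x)&=\int_{\rho(t)>\eta}\psi(x,t)\frac{\Omega(t)}{\rho(t)^Q}f(\gamma(x,t))\,dt,
\qquad T_{\Omega,*}f=\sup_{\eta>0}|T_{\Omega,\eta}f|,\\
M_\Omega f(x)&=\sup_{\eta>0}\eta^{-Q}\int_{\rho(t)<\eta}|\psi(x,t)\Omega(t)f(\gamma(x,t))|\,dt.
\end{align*}

\begin{theorem}\label{main}
Assume \textup{(A1)} and \textup{(A2)}, and let $K\subset U$ be compact. There is $\rho_0>0$ such that the following holds whenever $\psi$ is supported in $K\times\{\rho<\rho_0\}$. If $\Omega\in L\log L$ satisfies \eqref{cancel}, then
\[
\lambda\,|\{x\in U:T_{\Omega,*}f(x)>\lambda\}|\lesssim\|\Omega\|_{L\log L}\|f\|_{1},
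\qquad
\|T_{\Omega,*}f\|_2\lesssim\|\Omega\|_{L\log L}\|f\|_2
\]
for all $\lambda>0$. The limit $\lim_{\eta\to0}T_{\Omega,\eta}f$ exists almost everywhere for $f\in L^1_{\rm loc}(U)$, and it defines a bounded operator on $L^p(U)$ for $1<p<\infty$. The two displayed estimates also hold for $M_\Omega$, without \eqref{cancel}.
\end{theorem}

Here are three settings covered by the theorem. The hypotheses are verified in Section~\ref{sec:app}.

\medskip
\noindent\textbf{Riemannian manifolds.}
Take $\gamma(x,t)=\exp_x(\sum t_le_l(x))$ for a smooth local frame $(e_l)$. The kernel is then $\Omega(t)|t|^{-n}$ in geodesic coordinates centered at $x$.

\medskip
\noindent\textbf{H\"ormander vector fields.}
Take $\gamma(x,t)=\exp(\sum t_lX_l)x$, where the $X_l$ are the fields of a H\"ormander system together with their commutators. The system need not be equiregular. For the Grushin plane one has $(a_1,a_2,a_3)=(1,1,2)$ and
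\[
\gamma(x,t)=(x_1+t_1,\ x_2+x_1t_2+\tfrac12t_1t_2+t_3).
\]

\medskip
\noindent\textbf{Graded groups.}
Taking $\gamma(x,t)=xt^{-1}$ gives a different proof of Tao's theorem for integer dilation exponents. It includes the maximal truncation, whose weak type was noted as unproved by Sato \cite{Sa}.

\medskip
Several parts of the proof come from earlier work. As in \cite{Se}, a piece of the kernel lying near one ray has frequencies almost orthogonal to that ray. The overlap estimate in Section~\ref{sec:exc} is a variant of a BMO estimate in \cite{Tao}. To handle the supremum over truncations, we arrange the pieces in layers and apply the Rademacher--Menshov theorem. This device was used by Krause and Lacey \cite{KL} for oscillatory integrals, and by Lai \cite{Lai} and Lai and Xu \cite{LX} for rough kernels.

The new step is the orthogonality between different scales (Lemma~\ref{orth}). Seeger obtains it from the Fourier transform on $\R^n$, and Tao from an iterated $TT^*$ argument that uses the group law. In our setting each piece has its own coordinate system. We split the pieces into approximate joint eigenfunctions of the fields $X_l$, a notion that does not depend on coordinates, and apply the spectral theorem to one field at a time. The fields do not need to commute.

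Section~\ref{sec:red} reduces Theorem~\ref{main} to an $L^2$ bound and a core estimate for the bad function. The core estimate is proved in Section~\ref{sec:core}, using the orthogonality lemma proved in Section~\ref{sec:orth}. The $L^2$ bound is proved in Section~\ref{sec:L2}, and the required properties of $\gamma$ in Section~\ref{sec:geo}. Section~\ref{sec:app} contains the applications, and Appendix~\ref{app} states two classical results.

We use the following notation.
\begin{itemize}
\item $\Gamma(\cdot,t)$ is the inverse of $\gamma(\cdot,t)$, defined on compact sets for small $t$.
\item $\gamma_r(x,t)=\gamma(x,\delta_rt)$ and $\Gamma_r(y,t)=\Gamma(y,\delta_rt)$.
\item $\cR=\sum_la_lt_l\partial_{t_l}$ is the generator of the dilations, and $D=-i\nabla$.
\item A \emph{scale} is a number $r\in2^{\Z}$ with $r\le r_0$. The constant $r_0\in2^{\Z}$ is small, so that all points below stay in a fixed compact subset of $U$.
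\item Implicit constants may depend on $\gamma$, the $a_l$ and the cutoff functions, but not on $\Omega$, $f$, the scales, or the parameters $s$ and $\eps$.
\end{itemize}

\section{Proof of Theorem \ref{main}: reductions}\label{sec:red}

\subsection{The balls associated with $\gamma$}
Differentiate (A2) in $t_j$ at $t=0$, and use the symmetry of second derivatives. This gives
\begin{equation}\label{bracket}
[X_j,X_k]=\sum_{l:\,a_l\le a_j+a_k}c_{jk}^lX_l,\qquad c^l_{jk}\in C^\infty(U).
\end{equation}
Indeed, $c_{jk}^l=(\partial_{t_k}m_{lj}-\partial_{t_j}m_{lk})(\cdot,0)$, which vanishes for $a_l>a_j+a_k$.

Let $d_r(x,y)$ be the infimum of the times in which $x$ can be joined to $y$ by a path with velocity $\sum_lc_lr^{a_l}X_l$, where the $c_l$ are measurable and $|c_l|\le1$. Put
\[
V_r(x,\tau)=\{y:d_r(x,y)<\tau\},\qquad B(x,r)=V_r(x,1).
\]
The sets $B(x,r)$ are the balls of the Carnot--Carath\'eodory metric. Since $a_l\ge1$,
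\begin{equation}\label{monotone}
d_r\le(r'/r)\,d_{r'}\qquad\text{for }r'\le r.
\end{equation}
By (A1) and \eqref{bracket}, Lemma~\ref{nsw} applies. It provides the doubling property and the scaling maps $\Phi_{x,r}$, and gives $|V_r(x,\tau)|\approx\tau^n|B(x,r)|$ for small $\tau$. The local Hardy--Littlewood maximal operator $M$ of the balls $B(x,r)$ is therefore bounded on $L^2$ and of weak type $(1,1)$.

The next lemma collects what we need about $\gamma$. It is proved in Section~\ref{sec:geo}.

\begin{lemma}\label{geo}
The map $\Gamma$ satisfies \textup{(A1)} and \textup{(A2)}, with the fields $-X_l$. Moreover, the following hold uniformly for $r\le r_0$ and $t,t'\in[-2,2]^N$.
\begin{enumerate}[\upshape(i)]
\item Each $\partial_{t_k}\gamma_r$ is a combination of the vectors $r^{a_l}X_l(\gamma_r)$ with bounded coefficients. If $d_r(x,x')\le1$, then
\[
d_r(\gamma_r(x,t),\gamma_r(x',t'))\lesssim d_r(x,x')+|t-t'|.
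\]
The same is true of $\Gamma_r$.
\item If $I\subset[-2,2]^N$ is a cube of sufficiently small side length $\tau$, then
\[
\int_I|f(\gamma_r(x,t))|\,dt\lesssim\frac{\tau^{N-n}}{|B(x,r)|}\int_{B(x,Cr)}|f|.
\]
\item There is $\Theta_r(x,t)\in\R^N$, bounded together with its derivatives in $(x,t)$, such that for smooth $f$,
\[
\Big(\sum_l\Theta_{r,l}(x,t)\,r^{a_l}X_l+\cR\Big)\big[f(\gamma_r(x,t))\big]=0.
\]
Here the $X_l$ act in $x$.
\item For every unit vector $\omega\in\R^N$ and every $e>0$, the subsets of $[-2,2]^N$
\[
\{t:|\Theta_r(x,t)\cdot\omega|\le e\},\qquad\{t:|\Theta_r(\Gamma_r(y,t),t)\cdot\omega|\le e\}
\]
have measure $\lesssim e$.
\end{enumerate}
\end{lemma}

\subsection{Reduction to a dyadic maximal operator}
For a kernel $k$ supported in $\{\rho\le1\}$ and a scale $r$, define
\[
A_r^kf(x)=\int\psi(x,\delta_rt)\,k(t)f(\gamma_r(x,t))\,dt,\qquad
\|k\|_*=\|k\|_\infty+\|\cR k\|_\infty,
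\]
where $\cR k$ is a distributional derivative. Here $\psi$ may be any smooth function with compact support in $x$. The Jacobian of $\gamma(\cdot,t)$ is close to $1$, so
\begin{equation}\label{young}
\|A_r^kf\|_p\lesssim\|k\|_1\|f\|_p,\qquad1\le p\le\infty.
\end{equation}
The adjoint of $A_r^k$ has the same form, with $\Gamma$, $\bar k$ and another cutoff. By Lemma~\ref{geo}, every estimate proved for $A_r^k$ also applies to its adjoint.

Choose $0\le\varphi\in C_c^\infty(\frac14,1)$ with $\sum_{j\in\Z}\varphi(2^{-j}u)=1$ for $u>0$, and put $k_\Omega=\Omega\rho^{-Q}\varphi(\rho)$. Since $\cR\Omega=0$, we have
\[
\|k_\Omega\|_1\lesssim\|\Omega\|_1,\qquad\|k_\Omega\|_*\lesssim\|\Omega\|_\infty.
\]
Condition \eqref{cancel} is equivalent to $\int k_\Omega=0$. With $r,r'$ running over scales, let
\[
S_\Omega f=\sup_r\Big|\sum_{r'\ge r}A^{k_\Omega}_{r'}f\Big|.
\]
By monotone convergence, we may discard all scales below an arbitrary positive number, provided the bounds do not depend on it. Thus all sums over scales are finite.

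\begin{proposition}\label{L2}
If \eqref{cancel} holds, then $\|S_\Omega f\|_2\lesssim\|\Omega\|_{L\log L}\|f\|_2$.
\end{proposition}

\begin{proposition}\label{weak}
If \eqref{cancel} holds, then $\|S_\Omega f\|_{1,\infty}\lesssim\|\Omega\|_{L\log L}\|f\|_1$.
\end{proposition}

These propositions imply Theorem~\ref{main}, with $\rho_0=r_0/2$. To see this, choose the constant $c$ so that $|\Omega|-c$ satisfies \eqref{cancel}. Majorize $|\psi|$ by a smooth cutoff, and use that cutoff to define $S_{|\Omega|-c}$. By Lemma~\ref{geo}(ii),
\[
M_\Omega f\lesssim\|\Omega\|_1Mf+S_{|\Omega|-c}|f|,\qquad
T_{\Omega,*}f\lesssim S_\Omega f+M_\Omega f.
\]
This gives the maximal inequalities. For smooth $f$ we have $\psi(x,t)f(\gamma(x,t))=\psi(x,0)f(x)+O(\rho(t))$, so the principal value exists by \eqref{cancel}. The weak type estimate extends this to $L^1_{\rm loc}$. The $L^p$ bounds follow by interpolation and duality, since $T_{\Omega,\eta}^*$ is an operator of the same kind associated with $\Gamma$.

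Proposition~\ref{L2} is proved in Section~\ref{sec:L2}. We now turn to Proposition~\ref{weak}.

\subsection{Calder\'on--Zygmund decomposition}
By homogeneity, it suffices to prove $|\{S_\Omega f>1\}|\lesssim\|f\|_1$ when $\|\Omega\|_{L\log L}\le1$. We may take $f$ supported in a fixed compact set. Since $S_\Omega f$ also has fixed compact support, we may assume that $\|f\|_1$ is smaller than any prescribed constant. The Calder\'on--Zygmund decomposition at height $1$ (see \cite[Chapter I, \S4]{St}) then involves only small balls. It gives $f=g+b$, $b=\sum_ib_i$, and balls $B_i=B(y_i,\ell_i)$ with bounded overlap, such that
\[
\|g\|_2^2+\sum_i|B_i|\lesssim\|f\|_1,\quad
\operatorname{supp}b_i\subset B_i,\quad\int b_i=0,\quad\|b_i\|_1\lesssim|B_i|.
\]
Proposition~\ref{L2} and Chebyshev's inequality take care of $g$.

\subsection{The bad function: reduction to the core estimate}
Define $j_i\in\Z$ by $2^{j_i-1}<\ell_i\le2^{j_i}$, and put $r_{i,s}=2^{j_i+s}$. For a given $s$, we use only those $i$ for which $r_{i,s}$ is one of our scales. There are finitely many such $i$.

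Let $s_0$ be a large constant. By Lemma~\ref{geo}(i), the terms $A^k_{r_{i,s}}b_i$ with $s<s_0$ are supported in $\cE=\bigcup_iB(y_i,C\ell_i)$, and $|\cE|\lesssim\|f\|_1$. For $s\ge s_0$, set
\[
\eps_s=2^{-s/(2n+5)}.
\]

\begin{lemma}\label{core}
For each $s\ge s_0$ there is a set $\cE_s$ with $|\cE_s|\lesssim s^{2N+2}\eps_s^2\|f\|_1$ such that, for every kernel $k$,
\[
\Big\|\sup_r\Big|\sum_{i:\,r_{i,s}\ge r}A^k_{r_{i,s}}b_i\Big|\Big\|_{L^2(U\setminus\cE_s)}
\lesssim s^{3/2}\eps_s^{1/4}\|k\|_*\|f\|_1^{1/2}.
\]
\end{lemma}

Assume this lemma, and let $\Omega_s=\Omega\one_{\{|\Omega|\le\eps_s^{-1/8}\}}$. By \eqref{young},
\[
\sum_{s\ge s_0}\sum_i\big\|A_{r_{i,s}}^{k_{\Omega-\Omega_s}}b_i\big\|_1
\lesssim\|f\|_1\sum_{s\ge s_0}\|\Omega-\Omega_s\|_1\lesssim\|f\|_1.
\]
For $k=k_{\Omega_s}$, the bound in Lemma~\ref{core} is $O(s^{3/2}\eps_s^{1/8}\|f\|_1^{1/2})$, which is summable in $s$. The set $\cE\cup\bigcup_s\cE_s$ has measure $O(\|f\|_1)$. Outside it, $S_\Omega b$ is therefore bounded by the sum of a function with $L^1$ norm $O(\|f\|_1)$ and a function with $L^2$ norm $O(\|f\|_1^{1/2})$. Proposition~\ref{weak} follows by Chebyshev's inequality.

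\section{Proof of Lemma \ref{core}: the core estimate}\label{sec:core}

\subsection{Localization and microlocal decomposition}\label{sec:pieces}
This subsection is also used for the $L^2$ bound, so we allow more general data. Let $\eps>0$ be sufficiently small, and put
\[
\tau=\eps^2,\qquad\Lambda=\eps^{-4}.
\]
Suppose we are given finitely many scales $r_i$, sets $E_i\subset V_{r_i}(y_i,\tau)$ of positive measure with bounded overlap, and integrable functions $b_i$ vanishing outside $E_i$. Let $\|k\|_*\le1$.

Take a smooth partition of unity $\{\chi_\nu\}$ on $\R^N$, where $\chi_\nu$ is supported in the cube $I_\nu$ of side $2\tau$ centered at $t_\nu\in\tau\Z^N$, and $|\nabla\chi_\nu|\lesssim\tau^{-1}$. Keep the $O(\tau^{-N})$ indices for which $I_\nu$ meets $\{\rho\le1\}$. For $p=(i,\nu)$ and $r=r_p=r_i$, define
\begin{gather*}
f_p=A_r^{\chi_\nu k}b_i,\qquad x_p=\Gamma_r(y_i,t_\nu),\qquad\theta_p=\Theta_r(x_p,t_\nu),\\
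\Delta_p=|B(x_p,r)|,\qquad w_p=\tau^{N-n}\frac{|E_i|}{\Delta_p},\qquad c_p=\frac{\|b_i\|_1}{|E_i|}.
\end{gather*}
Thus $A_r^kb_i=\sum_\nu f_{(i,\nu)}$. By doubling, $\Delta_p\approx|B(x,r)|$ whenever $d_r(x,x_p)\lesssim1$, in particular for $x=y_i$.

Let $\Phi_p=\Phi_{x_p,r}$ and $Y_l=\Phi_p^*(r^{a_l}X_l)$. By Lemma~\ref{geo}(i), $f_p$ is supported in $\Phi_p(\{|u|\le C_1\tau\})$. Put $F_p=f_p\circ\Phi_p$, extended by zero to $\R^n$. Fix $\chi\in C_c^\infty(\{|u|<2C_1\tau\})$ with $\chi=1$ for $|u|\le C_1\tau$ and $|\partial^\alpha\chi|\lesssim_\alpha\tau^{-|\alpha|}$. Choose $C_2$ so that
\[
\Phi_p(\{|u|\le2C_1\tau\})\subset V_p:=V_r(x_p,C_2\tau),
\]
and write $LV_p=V_r(x_p,LC_2\tau)$. We have
\begin{equation}\label{mass}
|V_p|\approx\tau^n\Delta_p,\qquad w_p|V_p|\approx\tau^N|E_i|.
\end{equation}
For functions $h_p$ supported in $V_p$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
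\Big\|\sum_ph_p\Big\|_2^2\le\Big\|\sum_pw_p\one_{V_p}\Big\|_\infty\sum_p\frac{\|h_p\|_2^2}{w_p}.
\end{equation}

Define $\sigma_p(\xi)=(Y_l(0)\cdot\xi)_{l=1}^N\in\R^N$. By Lemma~\ref{nsw}, $|\sigma_p(\xi)|\approx|\xi|$. Split $F_p=F_p^{(0)}+F_p^{(1)}+F_p^{(2)}$ by restricting $\widehat F_p$ to the three sets
\begin{align*}
\Xi_p^{(0)}&=\{|\xi|\le\Lambda\},\\
\Xi_p^{(1)}&=\{|\xi|>\Lambda,\ |\theta_p\cdot\sigma_p(\xi)|>\eps|\sigma_p(\xi)|\},\\
\Xi_p^{(2)}&=\{|\xi|>\Lambda,\ |\theta_p\cdot\sigma_p(\xi)|\le\eps|\sigma_p(\xi)|\}.
\end{align*}
Put $f_p^{(j)}=(\chi F_p^{(j)})\circ\Phi_p^{-1}$. These three functions are supported in $V_p$, their sum is $f_p$, and $\|f_p^{(j)}\|_2^2\lesssim\Delta_p\|F_p^{(j)}\|_2^2$.

\begin{lemma}\label{piece}
We have
\[
\Delta_p\|F_p\|_2^2\lesssim c_p^2w_p^2|V_p|,\qquad
\Delta_p\|F_p^{(1)}\|_2^2\lesssim\eps^2c_p^2w_p^2|V_p|.
\]
If $\int b_i=0$ and $E_i\subset V_{r_i}(y_i,\eps^{2n+5})$, then the second bound also holds for $F_p^{(0)}$.
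\end{lemma}

\begin{proof}
Lemma~\ref{geo}(ii) gives $|F_p|\lesssim c_pw_p$, which proves the first bound.

For the second, write $F_p(u)=\int\alpha(u,t)\beta(u,t)\,dt$, where
\[
\alpha=\psi(\Phi_p(u),\delta_rt)\chi_\nu(t)k(t),\qquad\beta=b_i(\gamma_r(\Phi_p(u),t)).
\]
Let $z(u,t)=\sum_l\Theta_{r,l}(\Phi_p(u),t)Y_l(u)$ and $v=z(0,t_\nu)$. Then $v\cdot\xi=\theta_p\cdot\sigma_p(\xi)$. Lemma~\ref{geo}(iii) says that $z\cdot\nabla_u\beta=-\cR\beta$. Integrating by parts in $t$, we get $v\cdot\nabla F_p=\dv G_1+G_0$, where
\[
G_1=\int(v-z)\alpha\beta\,dt,\qquad
G_0=\int\big(\dv_u(z\alpha)+\cR\alpha+Q\alpha\big)\beta\,dt.
\]
This holds for smooth $b_i$, and hence in the sense of distributions for $b_i\in L^1$, by approximation and Lemma~\ref{geo}(ii). Both $G_0$ and $G_1$ are supported in $|u|\le C_1\tau$. There $|v-z|\lesssim\tau$ for $t\in I_\nu$, so
\[
|G_1|\lesssim\tau c_pw_p,\qquad|G_0|\lesssim\tau^{-1}c_pw_p.
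\]
On $\Xi_p^{(1)}$ we have $|v\cdot\xi|\gtrsim\eps|\xi|$. By Plancherel's theorem,
\[
\|F_p^{(1)}\|_2\lesssim\Big(\frac\tau\eps+\frac1{\eps\tau\Lambda}\Big)c_pw_p\tau^{n/2}=2\eps\,c_pw_p\tau^{n/2}.
\]

For the last assertion, let $|\xi|\le\Lambda$. We have $\widehat F_p(\xi)=\int f_pe_\xi\,dx$, where
\[
e_\xi\circ\Phi_p(u)=\chi(u)e^{-iu\cdot\xi}\,|\det\Phi_p'(u)|^{-1}.
\]
The function $e_\xi$ is $O(\Delta_p^{-1})$, and its Lipschitz constant for $d_r$ is $O(\Lambda\Delta_p^{-1})$. If $J(y,t)$ denotes the Jacobian of $\Gamma(\cdot,t)$, then
\[
\widehat F_p(\xi)=\int\chi_\nu(t)k(t)\int b_i(y)\Big[\psi(\Gamma_r(y,t),\delta_rt)\,e_\xi(\Gamma_r(y,t))\,J(y,\delta_rt)\Big]dy\,dt.
\]
By Lemma~\ref{geo}(i), the bracket is $O(\Lambda\Delta_p^{-1})$-Lipschitz in $y$ for $d_r$. The cancellation of $b_i$ gives $|\widehat F_p(\xi)|\lesssim\eps^{2n+5}\Lambda\tau^nc_pw_p$. Since $\eps^{2n+5}\Lambda^{1+n/2}=\eps$, we obtain $\|F_p^{(0)}\|_2\lesssim\eps\tau^nc_pw_p$, which suffices.
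\end{proof}

Next we show that few of the directions $\theta_p$ are close to a given hyperplane. For a unit vector $\omega\in\R^N$ and $L\ge1$, let
\[
\cP(\omega,L)=\{p:|\theta_p\cdot\omega|\le L\eps\}.
\]

\begin{lemma}\label{count}
Fix $L\geq1$. Let $\cP$ be either the set of all indices, in which case $e=1$, or the set $\cP(\omega,L)$, in which case $e=\eps$. For every scale $r$ and every $i$,
\[
\sum_{p\in\cP:\,r_p=r}w_p\one_{6V_p}\lesssim e,\qquad
\sum_{\nu:\,p=(i,\nu)\in\cP}w_p|V_p|\lesssim e|E_i|.
\]
\end{lemma}

\begin{proof}
Fix $x$ and $\nu$. If $p=(i,\nu)$, $r_p=r$ and $x\in6V_p$, then $E_i\subset V_r(\gamma_r(x,t_\nu),C\tau)$ by Lemma~\ref{geo}(i). By bounded overlap, the weights $w_p$ of these indices sum to $O(\tau^N)$. If one of them lies in $\cP(\omega,L)$, then $|\Theta_r(x,t)\cdot\omega|\lesssim\eps$ on $I_\nu$. By Lemma~\ref{geo}(iv), this happens for $O(\eps\tau^{-N})$ values of $\nu$. The first estimate follows.

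For fixed $i$, the second set in Lemma~\ref{geo}(iv) shows in the same way that $O(e\tau^{-N})$ values of $\nu$ occur. Now use \eqref{mass}.
\end{proof}

The main terms $f_p^{(2)}$ are controlled by the following lemma, proved in Section~\ref{sec:orth}.

\begin{lemma}\label{orth}
There is a constant $L_0$ with the following property. Let $\cP$ be a set of indices such that, for all unit vectors $\omega$,
\begin{equation}\label{overlap}
\sum_{p\in\cP}w_p\one_{V_p}\le\lambda_0,\qquad
\sum_{p\in\cP\cap\cP(\omega,L_0)}w_p\one_{V_p}\le\lambda_1.
\end{equation}
Then for all scalars $|\epsilon_p|\le1$,
\[
\Big\|\sum_{p\in\cP}\epsilon_pf_p^{(2)}\Big\|_2^2\lesssim\Big(\eps^2\lambda_0+\lambda_1\log\frac1\eps\Big)\sum_{p\in\cP}c_p^2w_p|V_p|.
\]
\end{lemma}

\subsection{The exceptional set}\label{sec:exc}
We return to Lemma~\ref{core}. Fix $s$, normalize $\|k\|_*\le1$, and take $\eps=\eps_s$, $E_i=B_i$ and $r_i=r_{i,s}$. By \eqref{monotone}, $B_i\subset V_{r_i}(y_i,\eps^{2n+5})$. Thus all of Lemma~\ref{piece} applies, with $c_p\lesssim1$.

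Choose an $\eps$-net of the unit sphere of $\R^N$ with $O(\eps^{1-N})$ points. The $\theta_p$ are bounded, so there is a constant $L_1$ such that each $\cP(\omega,L_0)$ lies in $\cP(\omega',L_1)$ for some $\omega'$ in the net. The \emph{test families} are these sets $\cP(\omega',L_1)$, with $e=\eps$, and the set of all indices, with $e=1$. For a test family $\cP$, put $W_\cP=\sum_{p\in\cP}w_p\one_{6V_p}$, and define
\[
\cE_s=\bigcup_\cP\{W_\cP>e\,\eps^{-1/2}\}.
\]

To estimate $|\cE_s|$, we first show that for every index $p$,
\begin{equation}\label{carleson}
\sum_{\substack{p'\in\cP,\ r_{p'}\le r_p\\6V_{p'}\cap6V_p\ne\emptyset}}w_{p'}|6V_{p'}|\lesssim es\,|V_p|.
\end{equation}
By \eqref{monotone}, each $6V_{p'}$ in the sum lies in $18V_p$. There are $O(s)$ scales between $\tau r_p$ and $r_p$, and each contributes $O(e|V_p|)$ by the first estimate of Lemma~\ref{count}. Suppose instead that $p'=(i',\nu')$ and $r_{p'}<\tau r_p$. The ball $B_{i'}$ is within $d_{r_{p'}}$-distance $O(1)$ of $x_{p'}$, so \eqref{monotone} gives $B_{i'}\subset CV_p$. By the second estimate of Lemma~\ref{count} and bounded overlap, these terms contribute $O(e|V_p|)$ in total. This proves \eqref{carleson}.

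Let $q=2N+2$. Expand $W_\cP^q$, order the factors by decreasing scale, and apply \eqref{carleson} $q-1$ times, starting with the last factor. With Lemma~\ref{count}, this gives
\[
\int W_\cP^q\lesssim(es)^{q-1}\sum_{p\in\cP}w_p|V_p|\lesssim(es)^q\|f\|_1.
\]
Hence $|\cE_s|\lesssim\eps^{1-N}(s\eps^{1/2})^q\|f\|_1=s^{2N+2}\eps^2\|f\|_1$, as required.

Call $p$ \emph{regular} if, for every test family $\cP$ and every $x\in V_p$,
\begin{equation}\label{regular}
\sum_{p'\in\cP:\,r_{p'}\ge r_p}w_{p'}\one_{4V_{p'}}(x)\le e\,\eps^{-1/2}.
\end{equation}
If $r_{p'}\ge r_p$ and $4V_{p'}$ meets $V_p$, then $V_p\subset6V_{p'}$ by \eqref{monotone}. Thus $V_p\subset\cE_s$ whenever $p$ is not regular, and we may discard those indices.

The regular indices satisfy \eqref{overlap} with $\lambda_0=\eps^{-1/2}$ and $\lambda_1=\eps^{1/2}$. Indeed, at a point $x$ one applies \eqref{regular} to a regular index of smallest scale with $x\in V_p$. We estimate $f_p^{(0)}$ and $f_p^{(1)}$ by Lemma~\ref{piece} and \eqref{CS}, and $f_p^{(2)}$ by Lemma~\ref{orth}. Since $\sum_pw_p|V_p|\lesssim\|f\|_1$, the result is
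\begin{equation}\label{signs}
\Big\|\sum_{p\text{ regular}}\epsilon_pf_p\Big\|_2^2\lesssim s\,\eps^{1/2}\|f\|_1\qquad\text{whenever }|\epsilon_p|\le1.
\end{equation}

\subsection{Linearization of the supremum}
For a regular index $p$, let $h(p)$ be the largest length $h$ of a chain $p_1,\dots,p_h=p$ of regular indices such that
\[
r_{p_{j+1}}<r_{p_j},\qquad V_{p_j}\cap V_{p_{j+1}}\ne\emptyset\qquad(1\le j<h).
\]
The scales along a chain decrease by a factor of at least $2$. For $x\in V_p$, \eqref{monotone} therefore gives
\[
d_{r_{p_j}}(x_{p_j},x)\le C_2\tau+2C_2\tau\sum_{i\ge1}2^{-i}=3C_2\tau.
\]
So $x\in4V_{p_j}$ for all $j$, and \eqref{regular} gives $\sum_jw_{p_j}\le\eps^{-1/2}$. By doubling, every weight is at least $2^{-Cs}$. Hence $h(p)\le2^{C's}$.

Define the layers $\beta_u=\sum_{h(p)=u}f_p$, the sum being over regular indices. If $x\in V_p\cap V_{p'}$ and $r_{p'}<r_p$, then $h(p')>h(p)$. Among the regular indices with $x\in V_p$, the condition $r_p\ge r$ is thus equivalent to $h(p)\le v$ for some $v=v(x,r)\geq0$. It follows that
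\[
\sup_r\Big|\sum_{p\text{ regular},\ r_p\ge r}f_p(x)\Big|\le\max_{v\le2^{C's}}\Big|\sum_{u\le v}\beta_u(x)\Big|.
\]
By \eqref{signs} and Lemma~\ref{RM}, the right side has $L^2$ norm $O(s^{3/2}\eps^{1/4}\|f\|_1^{1/2})$. This proves Lemma~\ref{core}. \qed

\section{Proof of Lemma \ref{orth}: orthogonality between scales}\label{sec:orth}

We may intersect each $\Xi_p^{(2)}$ with a large ball and let its radius tend to infinity at the end. All sums in this section are then finite, and all functions being summed are smooth.

Multiply $X_l$ by a real compactly supported cutoff equal to $1$ near all the sets $V_p$. Its flow induces a unitary group on $L^2(U)$. The generator is a self-adjoint operator $\cX_l$ which, on smooth functions supported in these sets, is given by
\[
\cX_l=-i\big(X_l+\tfrac12\dv X_l\big).
\]

\subsection{Decomposition according to approximate eigenvalues}
For $\xi\in\Xi_p^{(2)}$, let
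\[
J_p(\xi)=\{l:|\sigma_{p,l}(\xi)|\ge\eps|\sigma_p(\xi)|\}.
\]
This is a nonempty subset of $\{1,\dots,N\}$. It suffices to fix one such subset $J$ and to treat the frequencies with $J_p(\xi)=J$. Let $\cZ=\{\pm(1+\eps)^j:j\in\Z\}$. For $z=(z_l)_{l\in J}\in\cZ^J$, put
\[
\Xi_{p,z}=\Big\{\xi\in\Xi_p^{(2)}:J_p(\xi)=J,\ \ 1\le\frac{\sigma_{p,l}(\xi)}{r_p^{a_l}z_l}<1+\eps\ \text{ for all }l\in J\Big\}.
\]
For fixed $p$, these sets partition the frequencies under consideration. Let $\mu_{p,z}=\Delta_p\|\one_{\Xi_{p,z}}(D)F_p\|_2^2$. By Lemma~\ref{piece},
\begin{equation}\label{energy}
\mu:=\sum_{p\in\cP}\sum_z\frac{\mu_{p,z}}{w_p}\lesssim\sum_{p\in\cP}c_p^2w_p|V_p|.
\end{equation}

We claim that, for a suitable constant $L_0$ and every $z$,
\begin{equation}\label{fixedz}
\sum_{p\in\cP:\ \Xi_{p,z}\ne\emptyset}w_p\one_{V_p}\lesssim\lambda_1\log\frac1\eps.
\end{equation}
Regard $z$ as a vector of $\R^N$ whose coordinates outside $J$ vanish. If $\xi\in\Xi_{p,z}$, then $|\sigma_p(\xi)-\delta_{r_p}z|\lesssim\eps|\sigma_p(\xi)|$. Since $|\theta_p\cdot\sigma_p(\xi)|\le\eps|\sigma_p(\xi)|$ and $\theta_p$ is bounded,
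\[
p\in\cP(\omega,L_0),\qquad\text{where }\omega=\delta_{r_p}z/|\delta_{r_p}z|.
\]
If the exponents $a_l$, $l\in J$, are all equal, then $\omega$ does not depend on $r_p$. Otherwise, take $l,l'\in J$ with $a_l\ne a_{l'}$. The definition of $\Xi_{p,z}$ gives
\[
\eps/2\le r_p^{a_l-a_{l'}}|z_l/z_{l'}|\le2/\eps,
\]
which leaves $O(\log\frac1\eps)$ possible scales $r_p$. In both cases only $O(\log\frac1\eps)$ vectors $\omega$ occur, and \eqref{fixedz} follows from \eqref{overlap}.

\subsection{Wave packets}
A family $h=(h_{p,z})$ of functions supported in $V_p$ will be called a \emph{packet family} if
\begin{equation}\label{packet}
h_{p,z}=\Big(\sum_{j=1}^{C}\chi_{p,j}\cdot m_{p,z,j}(D)F_p\Big)\circ\Phi_p^{-1},
\end{equation}
where the following hold.
\begin{itemize}
\item The function $\chi_{p,j}$ is \emph{independent of $z$}, is supported in $|u|<2C_1\tau$, and satisfies $|\partial^\alpha\chi_{p,j}|\lesssim_\alpha\tau^{-|\alpha|}$.
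\item The multiplier $m_{p,z,j}$ is measurable, is $O(1)$, and vanishes outside $\Xi_{p,z}$.
\end{itemize}
The sets $\Xi_{p,z}$ are disjoint in $z$. By Plancherel's theorem, for every $\cZ'\subset\cZ^J$,
\begin{equation}\label{localorth}
\Big\|\sum_{z\in\cZ'}h_{p,z}\Big\|_2^2\lesssim\sum_{z\in\cZ'}\mu_{p,z}.
\end{equation}

\begin{lemma}\label{eigen}
If $l\in J$ and $h$ is a packet family, then so is the family $\cN_lh$ defined by
\[
(\cN_lh)_{p,z}=\frac{\cX_l-z_l}{\eps z_l}\,h_{p,z}.
\]
\end{lemma}

\begin{proof}
In the chart $\Phi_p$, the operator $r_p^{a_l}\cX_l$ takes the form
\[
P=\sigma_{p,l}(D)+\sum_{i=1}^n\alpha_i(u)D_i+\alpha_0(u).
\]
The coefficients have uniformly bounded derivatives, and $\alpha_i(0)=0$ for $i\ge1$. Let $\zeta=r_p^{a_l}z_l$, and let $\tilde\chi G$ be one term in \eqref{packet}, with $G=m_{p,z,j}(D)F_p$. By the product rule,
\[
\frac{P-\zeta}{\eps\zeta}(\tilde\chi G)
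=\tilde\chi\cdot\frac{\sigma_{p,l}(D)-\zeta}{\eps\zeta}G
+\sum_{i=1}^n\frac{\alpha_i\tilde\chi}\tau\cdot\frac{\tau D_i}{\eps\zeta}G
+(\tau P\tilde\chi)\cdot\frac1{\eps\tau\zeta}G.
\]
The functions $\alpha_i\tilde\chi/\tau$ and $\tau P\tilde\chi$ are independent of $z$, and obey the same kind of bounds as $\tilde\chi$. On $\Xi_{p,z}$, the first multiplier takes values in $[0,1)$. On that set we also have $|\zeta|\gtrsim\eps|\xi|>\eps^{-3}$. Since $\tau=\eps^2$, the remaining multipliers are $O(1)$.
\end{proof}

\subsection{Separating one coordinate at a time}
For $\zeta\in\cZ$, define
\[
q_\zeta(\sigma)=\frac{\sigma/\zeta}{1+\eps^{-2}(\sigma/\zeta-1)^2},\qquad\sigma\in\R.
\]
We have $\sum_\zeta q_\zeta(\sigma)^2\lesssim1$. Indeed, for $\sigma\ne0$ the numbers $x=\sigma/\zeta$ form two geometric sequences of ratio $1+\eps$. Those with $|x-1|\le\frac12$ are $c\eps$-separated, and contribute $O(1)$. For the others $|q_\zeta(\sigma)|\lesssim\eps^2\min(|x|,|x|^{-1})$, and they contribute $O(\eps^3)$. By the spectral theorem and duality,
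\begin{equation}\label{spectral}
\Big\|\sum_\zeta q_\zeta(\cX_l)g_\zeta\Big\|_2^2\lesssim\sum_\zeta\|g_\zeta\|_2^2
\end{equation}
for arbitrary $g_\zeta\in L^2(U)$.

For $I\subset J$ and a packet family $h$, put
\[
\mathcal Q_I(h)=\sum_{y\in\cZ^I}\Big\|\sum_{p\in\cP}\ \sum_{z:\,z|_I=y}h_{p,z}\Big\|_2^2.
\]
Combining \eqref{CS} and \eqref{localorth} with \eqref{overlap}, and then with \eqref{fixedz}, we get
\begin{equation}\label{ends}
\mathcal Q_I(h)\lesssim\lambda_0\mu\quad\text{for all }I,\qquad
\mathcal Q_J(h)\lesssim\lambda_1\mu\log\frac1\eps.
\end{equation}
Let $l\in J\setminus I$. The definitions of $q_\zeta$ and $\cN_l$ give the identity
\[
h_{p,z}=q_{z_l}(\cX_l)\,(h+\cN_l^2h)_{p,z}-\eps\,(\cN_lh)_{p,z}.
\]
The operator $q_{z_l}(\cX_l)$ depends neither on $p$ nor on the other coordinates of $z$. We may therefore apply \eqref{spectral} to the first term, for each fixed $y\in\cZ^I$. To the second term we apply Lemma~\ref{eigen} and the first bound in \eqref{ends}. This gives
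\[
\mathcal Q_I(h)\lesssim\mathcal Q_{I\cup\{l\}}(h+\cN_l^2h)+\eps^2\lambda_0\mu.
\]
By Lemma~\ref{eigen}, $h+\cN_l^2h$ is again a packet family. Starting from $I=\emptyset$, we reach $I=J$ in at most $N$ steps. The second bound in \eqref{ends} then gives
\[
\Big\|\sum_{p\in\cP}\sum_zh_{p,z}\Big\|_2^2=\mathcal Q_\emptyset(h)\lesssim\Big(\eps^2\lambda_0+\lambda_1\log\frac1\eps\Big)\mu.
\]
Take $h_{p,z}=\epsilon_p(\chi\cdot\one_{\Xi_{p,z}}(D)F_p)\circ\Phi_p^{-1}$, use \eqref{energy}, and sum over $J$. This proves Lemma~\ref{orth}. \qed

\section{Proof of Proposition \ref{L2}: the $L^2$ estimate}\label{sec:L2}

From Section~\ref{sec:core} we use only Subsection~\ref{sec:pieces}. For smooth $g$ supported in our fixed compact set, put
\[
[g]_r=r\|g\|_2+\sum_l\|r^{a_l}X_lg\|_2.
\]
Then $[g]_{r'}\le(r'/r)[g]_r$ for $r'\le r$. We say that an operator $T$ \emph{cancels at scale $r$} if $\|T\|_{2\to2}\lesssim1$ and $\|Tg\|_2\lesssim[g]_r$.

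Integrate along the segment from $0$ to $t$ and use Lemma~\ref{geo}(i). For $\rho(t)\le1$, this gives
\begin{equation}\label{poincare}
\|\psi(\cdot,\delta_rt)\,g(\gamma_r(\cdot,t))-\psi(\cdot,0)\,g\|_2\lesssim[g]_r.
\end{equation}
In particular, if $\int k=0$ and $\|k\|_1\lesssim1$, then $A_r^k$ and its adjoint cancel at scale $r$.

\begin{lemma}\label{smoothing}
If $T$ cancels at scale $r'\le r$, then
\[
\|TA_r^k\|_{2\to2}+\|T(A_r^k)^*\|_{2\to2}\lesssim(r'/r)^{1/17}\|k\|_*.
\]
\end{lemma}

\begin{proof}
It suffices to treat $A_r^k$ with $\|k\|_*\le1$. Cover the relevant compact set by balls $E_i=V_r(y_i,\tau)$ with bounded overlap. Write $f=\sum b_i$ there, where the $b_i$ are restrictions of $f$ to disjoint subsets of the $E_i$. Apply Subsection~\ref{sec:pieces} with $r_i=r$ for all $i$. By \eqref{mass},
\[
\sum_pc_p^2w_p|V_p|\lesssim\sum_i\|b_i\|_2^2\le\|f\|_2^2.
\]
There is only one scale, so Lemma~\ref{count} gives \eqref{overlap} with $\lambda_0\lesssim1$ and $\lambda_1\lesssim\eps$.

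Let $g=\sum_pf_p^{(0)}$. The frequencies of $F_p^{(0)}$ are at most $\Lambda$, so Lemma~\ref{piece} and \eqref{CS} give $[g]_r\lesssim\eps^{-4}\|f\|_2$. Together with Lemma~\ref{orth}, they also give $\|A_r^kf-g\|_2\lesssim\eps^{1/4}\|f\|_2$. Hence
\[
\|TA_r^kf\|_2\lesssim\big((r'/r)\eps^{-4}+\eps^{1/4}\big)\|f\|_2.
\]
Choose $\eps$ to be a small constant multiple of $(r'/r)^{4/17}$.
\end{proof}

The rest of the argument follows the scheme of Duoandikoetxea and Rubio de Francia \cite{DR}, with scales spaced according to the size of $\Omega$, as in \cite{Tao,Sa}. We first prove that, for each integer $L\ge1$ and each $\Omega$ satisfying \eqref{cancel},
\begin{equation}\label{linearL}
\|\Omega\|_1\le1,\quad\|\Omega\|_\infty\le2^L
\quad\Longrightarrow\quad\|S_\Omega f\|_2\lesssim L\|f\|_2.
\end{equation}
Let $\kappa=17(L+1)$, and divide the scales $2^j$ into $2\kappa$ classes according to $j$ modulo $2\kappa$. It suffices to obtain the bound $O(1)$ for each class. Write the members of one class as $r_j=2^{j_0+2\kappa j}$. Let $T_j=A_{r_j}^{k_\Omega}$, with $T_j=0$ if $r_j$ is not one of our scales.

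Choose $\psi_1\in C_c^\infty(U)$ equal to $1$ on the $x$-support of $\psi$, and $k_0\in C_c^\infty(\{\rho<1\})$ with $\int k_0=1$. For $r_j\le r_0$, let $P_j$ be the operator $A^{k_0}_{2^{-\kappa}r_j}$ formed with the cutoff $\psi_1$. By \eqref{poincare}, $\psi_1-P_j$ cancels at scale $2^{-\kappa}r_j$. Lemma~\ref{smoothing}, \eqref{young} and the choice of $\kappa$ give
\begin{gather*}
\|T_jT_{j'}^*\|+\|T_j^*T_{j'}\|\lesssim2^{-|j-j'|},\\
\|(\psi_1-P_j)T_{j+u}\|\lesssim2^{-u}\quad(u\ge0),\qquad
\|P_jT_{j-u}\|\lesssim2^{-u}\quad(u\ge1).
\end{gather*}
By the Cotlar--Stein lemma, $T=\sum_jT_j$ has norm $O(1)$. Moreover,
\[
\sum_{j'\ge j}T_{j'}f=P_jTf+\sum_{u\ge0}(\psi_1-P_j)T_{j+u}f-\sum_{u\ge1}P_jT_{j-u}f.
\]
The first term is $O(M(Tf))$ by Lemma~\ref{geo}(ii). For fixed $u$, let $R_j$ denote either $(\psi_1-P_j)T_{j+u}$ or $P_jT_{j-u}$. Then
\[
\|R_jR_{j'}^*\|\lesssim\min(4^{-u},2^{-|j-j'|})\le2^{-u}2^{-|j-j'|/2}.
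\]
Schur's test gives $\sum_j\|R_jf\|_2^2\lesssim2^{-u}\|f\|_2^2$. Bounding the supremum in $j$ by the square sum and adding over $u$ proves \eqref{linearL}.

Now let $\|\Omega\|_{L\log L}\le1$. Put $G_1=\{|\Omega|\le2\}$ and $G_L=\{2^{L-1}<|\Omega|\le2^L\}$ for $L\ge2$. Let $\Omega^L$ be $\Omega\one_{G_L}$ minus the constant that restores \eqref{cancel}. Then $\Omega=\sum_L\Omega^L$ in $L^1$. With $\nu_L=\|\Omega\one_{G_L}\|_1+2^{-L}$, we have $\|\Omega^L\|_1\lesssim\nu_L$ and $\|\Omega^L\|_\infty\lesssim4^L\nu_L$. By \eqref{linearL},
\[
\|S_\Omega f\|_2\lesssim\sum_LL\nu_L\|f\|_2\lesssim\|f\|_2.
\]
This proves Proposition~\ref{L2}. \qed

\section{Proof of Lemma \ref{geo}}\label{sec:geo}

Call a smooth matrix $G(x,t)$ \emph{graded} if $|G_{lk}(x,t)|\lesssim\rho(t)^{a_l-a_k}$ whenever $a_l>a_k$. Equivalently, $\delta_{\rho(t)}^{-1}G\,\delta_{\rho(t)}$ is bounded. Products of graded matrices are graded. For graded $G$, Taylor's formula in $r$ shows that
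\[
G^r(x,t)=\delta_r^{-1}G(x,\delta_rt)\,\delta_r
\]
is smooth in $(x,t,r)$ up to $r=0$. Suppose also that $G(x,0)=I$. Then $G^0_{lk}$ is the $(l,k)$ entry of $I$ when $a_l\le a_k$. When $a_l>a_k$, it is a polynomial in $t$ of weighted degree $a_l-a_k$. In particular, $G^r$ has a bounded inverse for small $r$ and bounded $t$.

\medskip
\noindent\textbf{The derivative in $x$.}
We claim that
\begin{equation}\label{push}
\partial_x\gamma(x,t)\,X_k(x)=\sum_lH_{lk}(x,t)X_l(\gamma(x,t)),
\end{equation}
where $H$ and $H^{-1}$ are graded and $H(x,0)=I$.

By (A2), $u\mapsto\gamma(\cdot,\delta_ut)$, $0\le u\le1$, is the flow of the time-dependent field $Z_u=\sum_iv_iX_i$, where
\[
v_i(y)=u^{-1}\tilde v_i(y,\delta_ut),\qquad\tilde v_i(y,t)=\sum_km_{ik}(\Gamma(y,t),t)\,a_kt_k.
\]
We have $|\tilde v_i|\lesssim\rho(t)^{a_i}$. So the Taylor coefficients of $\tilde v_i$ in $t$ of weighted degree less than $a_i$ vanish for all $y$. Hence $v_i$ is smooth in $(y,t,u)$, and $v_i$ and its $y$-derivatives are $O(\rho(t)^{a_i})$. By \eqref{bracket},
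\[
[X_k,Z_u]=\sum_lC_{lk}X_l,\qquad C_{lk}=X_kv_l+\sum_iv_ic_{ki}^l,
\]
and $C$ is graded, uniformly in $u$.

Solve $\dot H=CH$, $H(0)=I$, along the flow line starting at $x$. Direct differentiation shows that $\xi=\sum_lH_{lk}X_l$ solves the variational equation $\dot\xi=(\partial_yZ_u)\xi$, with initial value $X_k(x)$. At $u=1$ this is \eqref{push}. The matrix $\delta_{\rho(t)}^{-1}H\delta_{\rho(t)}$ solves a linear equation with bounded coefficients, so it and its inverse are bounded. Finally, $C=0$ when $t=0$. The claim is proved.

\medskip
\noindent\textbf{The inverse map.}
Let $G=H^{-1}m$. Differentiating $\gamma(\Gamma(y,t),t)=y$ and using \eqref{push}, we obtain
\[
\partial_{t_k}\Gamma=-\sum_lG_{lk}(\Gamma,t)X_l(\Gamma).
\]
Since $G$ is graded and $G(x,0)=I$, the map $\Gamma$ satisfies (A1) and (A2) with the fields $-X_l$. These fields define the same distances $d_r$.

\medskip
\noindent\textbf{Proof of (i).}
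In terms of the fields $r^{a_l}X_l$, the derivatives of $\gamma_r$ in $t$ and in $x$ are given by the bounded matrices $m^r$ and $H^r$. Integrating along paths proves (i).

\medskip
\noindent\textbf{Proof of (ii).}
Let $t_0$ be the center of $I$, and let $\Phi=\Phi_{\gamma_r(x,t_0),r}$. The map $t\mapsto\Phi^{-1}(\gamma_r(x,t))$ on $I$ has derivative $(Y_1|\cdots|Y_N)\,m^r$ and bounded second derivatives. At $t_0$, some $n\times n$ minor of the derivative has modulus $\gtrsim1$. Fix the other $N-n$ variables. If $\tau$ is small, the map is injective in the remaining $n$ variables, with Jacobian $\gtrsim1$. Changing variables and using $|\det\Phi'|\approx|B(x,r)|$ gives (ii).

\medskip
\noindent\textbf{Proof of (iii) and (iv).}
Put $\Theta_r(x,t)=-G^r(x,t)(a_kt_k)_{k=1}^N$. Then $H^r\Theta_r+m^r(a_kt_k)_k=0$, which is the identity in (iii).

At $r=0$, the component $\Theta_{0,l}$ equals $-a_lt_l$ plus a polynomial in those $t_k$ with $a_k<a_l$. Therefore $|\det\partial_t\Theta_0|=a_1\cdots a_N$. As functions of $t$, the maps $\Theta_r(y,t)$ and $\Theta_r(\Gamma_r(y,t),t)$ differ from $\Theta_0(y,t)$ by $O(r)$ in $C^2$. For small $r$, their inner products with $\omega$ thus have gradients bounded below and second derivatives bounded above. Divide $[-2,2]^N$ into $O(1)$ cubes, on each of which one partial derivative is bounded below in modulus. Fubini's theorem gives (iv). \qed

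\medskip
The proof of Theorem~\ref{main} is now complete.

\section{Applications of the main theorem}\label{sec:app}

\subsection{Riemannian manifolds}

\begin{theorem}
Let $\mathcal M$ be a smooth Riemannian manifold of dimension $n$, and let $e_1,\dots,e_n$ be a smooth frame near a compact set $K$. There is $\rho_0>0$ such that, for every $\Omega\in L\log L(\mathbb S^{n-1})$ with mean value zero, the operator
\[
f\longmapsto\sup_{0<\eta<\rho_0}\Big|\int_{\eta<|t|<\rho_0}\frac{\Omega(t/|t|)}{|t|^n}f\Big(\exp_x\sum_lt_le_l(x)\Big)dt\Big|
\]
maps $L^1(\mathcal M)$ to $L^{1,\infty}(K)$ with norm $\lesssim\|\Omega\|_{L\log L}$.
\end{theorem}

\begin{proof}
Cover $K$ by finitely many coordinate patches. In each, the Riemannian volume is comparable to Lebesgue measure. Take $a_l=1$ for all $l$. Then $X_l=e_l$, so (A1) holds.

When the exponents are equal, (A2) always follows from (A1). Indeed, let $X$ be the matrix with columns $X_l$, let $X^+=X^T(XX^T)^{-1}$, and take
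\[
m=I+X^+(\gamma)\big(\partial_t\gamma-X(\gamma)\big).
\]
Finally, the doubly truncated integral is the difference of two operators $T_{\Omega,\eta}$, for a cutoff equal to $1$ on the relevant set. Theorem~\ref{main} applies.
\end{proof}

The same argument covers $\gamma(x,t)=x+A(x)t$ for any smooth invertible matrix $A(x)$.

\subsection{H\"ormander vector fields}

\begin{theorem}\label{horm}
Let $X_1,\dots,X_N$ be smooth real vector fields which span at every point of $U$ and satisfy \eqref{bracket}. Then the conclusions of Theorem~\ref{main} hold for $\gamma(x,t)=\exp(\sum_lt_lX_l)x$.

In particular, suppose that a system of vector fields satisfies H\"ormander's condition of step at most $q$. Then one may take for $X_l$ all its iterated commutators of length at most $q$, with $a_l$ equal to the length.
\end{theorem}

\begin{proof}
Condition (A1) is assumed. Put $Z=\sum_lt_lX_l$. The proof of \eqref{push}, with $v_i=t_i$, gives
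\[
\partial_x(e^{uZ})(x)\,X_k(x)=\sum_lH_{lk}(x,t,u)X_l(e^{uZ}x).
\]
Here $H$ is smooth, graded uniformly for $0\le u\le1$, and equal to $I$ at $t=0$. By Duhamel's formula,
\[
\partial_{t_k}(e^Zx)=\int_0^1\partial_x(e^{(1-u)Z})(e^{uZ}x)\,X_k(e^{uZ}x)\,du.
\]
Thus (A2) holds with $m(x,t)=\int_0^1H(e^{uZ}x,t,1-u)\,du$.

For a list of commutators, \eqref{bracket} follows from the Jacobi identity when $a_j+a_k\le q$, and from the spanning property otherwise.
\end{proof}

\subsection{Graded groups}

\begin{theorem}
Let $\mathbb G=\R^N$ be a graded nilpotent group in exponential coordinates, with automorphic dilations $\delta_r$. If $\Omega\in L\log L$ satisfies \eqref{cancel}, then
\[
f\longmapsto\sup_{\eta>0}\Big|\int_{\rho(t)>\eta}\frac{\Omega(t)}{\rho(t)^Q}f(xt^{-1})\,dt\Big|
\]
is of weak type $(1,1)$ on $\mathbb G$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{horm} to the negatives of the left invariant coordinate fields, with $\psi=1$ near $(0,0)$. This gives the estimate when $x$ and the support of $f$ are restricted to a small neighborhood of the identity. The estimate is invariant under dilations, so the same constant works for every compact set. Approximation completes the proof.
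\end{proof}

\appendix
\section{Two classical results}\label{app}

The first result is due to Nagel, Stein and Wainger \cite{NSW}. See \cite[Section 7.1]{SS} for the formulation in terms of scaling maps.

\begin{lemma}\label{nsw}
Suppose that the smooth fields $X_1,\dots,X_N$ span at each point and satisfy \eqref{bracket}. Uniformly for $x$ in a compact set and for small $r$, the following hold.
\begin{enumerate}[\upshape(i)]
\item $|B(x,2r)|\lesssim|B(x,r)|$.
\item There is a smooth diffeomorphism $\Phi=\Phi_{x,r}$ from the unit ball of $\R^n$ onto a neighborhood of $x$, with $\Phi(0)=x$ and $|\det\Phi'|\approx|B(x,r)|$.
\item The fields $Y_l=\Phi^*(r^{a_l}X_l)$ are bounded in $C^j$ for every $j$. At each point, some $n\times n$ minor of $(Y_1|\cdots|Y_N)$ has modulus $\gtrsim1$.
\end{enumerate}
\end{lemma}

We have also used the following direct consequences. By (iii), $d_r(\Phi(u),\Phi(u'))\approx|u-u'|$ for $|u|,|u'|\le\frac12$, and a path from $x$ needs $d_r$-time $\gtrsim1$ to leave $\Phi(\{|u|\le\frac12\})$. Hence $|V_r(x,\tau)|\approx\tau^n|B(x,r)|$ for small $\tau$. For a fixed smooth function $h$ on $U$, the derivatives of $h\circ\Phi$ are uniformly bounded, again by (iii). So are the derivatives of $\log|\det\Phi'|$, because
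\[
\dv Y_l+Y_l\log|\det\Phi'|=(r^{a_l}\dv X_l)\circ\Phi.
\]

The second result is the Rademacher--Menshov theorem, in the form given in \cite[Theorem 10.6]{DTT}.

\begin{lemma}\label{RM}
If $\|\sum_{u=1}^h\epsilon_u\beta_u\|_2\le B$ for all signs $\epsilon_u=\pm1$, then
\[
\Big\|\max_{v\le h}\Big|\sum_{u\le v}\beta_u\Big|\Big\|_2\lesssim B\log(2+h).
\]
\end{lemma}

\begin{thebibliography}{99}

\bibitem{BS} A. Bhojak and S. Shrivastava, \emph{Endpoint variation and jump inequalities for rough singular integrals}, arXiv:2602.21888.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. (2) \textbf{128} (1988), 19--42.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. (2) \textbf{150} (1999), 489--577.

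\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators. II}, Invent. Math. \textbf{93} (1988), 225--237.

\bibitem{DTT} C. Demeter, T. Tao and C. Thiele, \emph{Maximal multilinear operators}, Trans. Amer. Math. Soc. \textbf{360} (2008), 4989--5042.

\bibitem{DL} Y. Ding and X. Lai, \emph{Weak type $(1,1)$ bound criterion for singular integrals with rough kernel and its applications}, Trans. Amer. Math. Soc. \textbf{371} (2019), 1649--1675.

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. \textbf{84} (1986), 541--561.

\bibitem{Ho} S. Hofmann, \emph{Weak $(1,1)$ boundedness of singular integrals with nonsmooth kernel}, Proc. Amer. Math. Soc. \textbf{103} (1988), 260--264.

\bibitem{KL} B. Krause and M. T. Lacey, \emph{Sparse bounds for maximally truncated oscillatory singular integrals}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020), 415--435.

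\bibitem{Lai} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, arXiv:2508.17737.

\bibitem{LX} X. Lai and L. Xu, \emph{Weak type $(1,1)$ bound criterion for maximal truncated singular integral operators with rough kernels}, arXiv preprint, October 2026.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields. I. Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{Sa} S. Sato, \emph{Estimates for singular integrals on homogeneous groups}, arXiv:1011.5719.

\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{StSt} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms II: the $L^p$ theory}, arXiv:1105.4590.

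\bibitem{SS} B. Stovall and B. Street, \emph{Coordinates adapted to vector fields: canonical coordinates}, Geom. Funct. Anal. \textbf{28} (2018), 1780--1862.

\bibitem{Tao} T. Tao, \emph{The weak-type $(1,1)$ of $L\log L$ homogeneous convolution operator}, Indiana Univ. Math. J. \textbf{48} (1999), 1547--1584.

\bibitem{Wu} Y. Wu, \emph{Sparse bounds for maximal rough singular integrals}, arXiv:2609.03751.

\end{thebibliography}

\end{document}
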